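\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\nN}{\overline{N}}

\begin{document}
\title{The maximum number of edges in $k$-critical graphs for $k\ge 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is $k$-critical if it is minimal, under taking subgraphs, with chromatic number $k$.
Let $f_k(n)$ be the largest number of edges of such a graph on $n$ vertices.
We prove that $f_k(n)=\left(1-\frac1{k-4}\right)\frac{n^2}{2}-\Theta(n^{3/2})$ for every $k\ge 9$.
This formula is false for $k\le 6$, so its validity remains open only for $k=7$ and $k=8$.
In these two cases we prove the lower bound, and we determine $f_k(n)/n^2$ to within $0.028$ and $0.006$, respectively.
We also improve the upper bound for $k=6$.
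The upper bounds come from two new lemmas on cliques in critical graphs, one proved by recoloring and one by linear algebra.
\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple.
A graph is \emph{$k$-critical} if it has chromatic number $k$ while all of its proper subgraphs are $(k-1)$-colorable.
For $k\ge4$, let $f_k(n)$ be the maximum number of edges in a $k$-critical graph on $n$ vertices.
The problem of estimating $f_k(n)$, and in particular of finding $\lim_{n\to\infty}f_k(n)/n^2$, goes back to Erd\H{o}s (see \cite{JT}).
We write $T_r(n)$ for the Tur\'an graph, the complete $r$-partite graph on $n$ vertices with parts as equal as possible.

The first dense examples are due to Dirac \cite{D}, whose join of two odd cycles gives $f_6(n)\ge \frac14n^2+n$ for $n\equiv 2\pmod 4$.
Toft \cite{Toft70} showed that $f_k(n)$ is quadratic for every $k\ge4$.
His graphs have about $\frac1{16}n^2$ edges for $k=4$, about $\frac4{31}n^2$ edges for $k=5$, and about $\big(\frac12-\frac{3}{2k-\delta_k}\big)n^2$ edges for $k\ge6$, where $0\le\delta_k<2$.
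Pegden \cite{P} later found triangle-free $k$-critical graphs with $(\frac14-o(1))n^2$ edges for all $k\ge 6$.

In the other direction, Stiebitz \cite{S} proved that $f_k(n)<e(T_{k-2}(n))$ for large $n$.
Luo, Ma and Yang \cite{LMY} improved this to
\begin{equation}\label{equ:old}
f_k(n)\le e(T_{k-2}(n))-\frac{n^2}{36(k-1)^2},
\end{equation}
and also showed that $f_4(n)<0.164n^2$.
They pointed out that their method cannot reach $e(T_{k-3}(n))$.
One of their tools, which we use as well, is the theorem of Abbott and Zhou \cite{AZ} that an $n$-vertex $k$-critical graph has at most $n$ copies of $K_{k-1}$; see \cite{GM,W} for its sharp form.

Our main result determines $f_k(n)$ asymptotically, together with the order of the second term, for all $k\ge9$.

\begin{thm}\label{Thm-general}
For every integer $k\ge 9$ there are constants $c_k,C_k>0$ such that, for all sufficiently large $n$,
$$e(T_{k-4}(n))-C_kn^{3/2}\le f_k(n)\le e(T_{k-4}(n))-c_kn^{3/2}.$$
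In particular, $\lim_{n\to\infty}f_k(n)/n^2=\frac{k-5}{2(k-4)}$.
\end{thm}

The graphs of Toft and Dirac show that the upper bound fails for $k=5$ and $k=6$.
So the range of Theorem~\ref{Thm-general} misses at most two values, $k=7$ and $k=8$.
We do not settle these two cases, but our second result narrows the gap considerably.

\begin{thm}\label{Thm-small}
For sufficiently large $n$ we have $f_6(n)<\frac13n^2$,
$$\tfrac13n^2-O(n^{3/2})\le f_7(n)<\tfrac{13}{36}n^2\quad\mbox{and}\quad \tfrac38n^2-O(n^{3/2})\le f_8(n)<\tfrac{8}{21}n^2.$$
\end{thm}

For comparison, the leading constants in \eqref{equ:old} for $k=6,7,8$ exceed $0.373$, $0.399$ and $0.416$.
Our lower bounds are larger than those of Toft for every $k\ge7$.

A graph with more than $e(T_{k-4}(n))$ edges contains a clique on $k-3$ vertices.
To prove the upper bounds, we show that cliques on $k-2$ or $k-3$ vertices force many non-edges in a $k$-critical graph (Lemmas~\ref{key1} and~\ref{key2}).
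We apply these lemmas to a clique chosen greedily by degree, as in the work of Bollob\'as and Nikiforov \cite{BN}.
Vertices of small degree cannot simply be discarded, since they may be the reason why the other edges are critical.
We therefore remove them in a way that keeps track of their non-edges.

We write $N(x)$ for the neighborhood of $x$ and $\nN(x):=V(G)\setminus N(x)$ for its set of \emph{non-neighbors}; note that $x\in\nN(x)$.
Also $a^+:=\max\{a,0\}$ and $[q]:=\{1,\dots,q\}$.
Throughout the paper $k$ is fixed, implicit constants may depend on $k$, and
$$q:=k-1,\qquad r:=k-4.$$

Section~2 contains the two key lemmas and Section~3 the construction.
In Section~4 we prove a stability result, which gives Theorem~\ref{Thm-small}.
We finish the proof of Theorem~\ref{Thm-general} in Section~5.

\section{Key lemmas}
If $uv$ is an edge of a $k$-critical graph $G$, then $G-uv$ has a $q$-coloring.
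In any such coloring $u$ and $v$ have the same color, and each of them has a neighbor of every other color, as otherwise $G$ would be $q$-colorable.
We use this fact without further mention.

The first lemma concerns cliques on $q-1=k-2$ vertices.
It develops the key lemma of \cite{LMY} and the degree inequality for 2-paths in 4-critical graphs derived there.

\begin{lem}\label{key1}
Let $G$ be $k$-critical, let $X$ be a set of $q$ vertices, and let $v\in X$ be such that $X\setminus\{v\}$ is a clique.
For $t\in V(G)$ put $\ell(t):=|X\cap\nN(t)|$.
Let $A$ be the set of vertices $u\notin X$ such that $\ell(u)=1$ and the non-neighbor of $u$ in $X$ is adjacent to $v$. Then
$$|A|\le 2+\sum_{t\in V(G)}(\ell(t)-2)^+.$$
\end{lem}

\begin{proof}
For $u\in A$ let $x_u$ be its non-neighbor in $X$.
Then $x_u\ne v$, so $uv$ is an edge; fix a $q$-coloring $c_u$ of $G-uv$.
Every vertex of $X\setminus\{v\}$ is adjacent to $u$ or to $v$, so the vertices of $X$ get distinct colors.
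Name the colors by the elements of $X$, so that $c_u(x)=x$ for $x\in X$.
Then $c_u(u)=v$, and $c_u(t)\in X\cap\nN(t)$ for every $t\neq u$.
In particular, $c_u(u')=x_{u'}$ for all $u'\in A\setminus\{u\}$.

For $B\subseteq A$ define
$$L_B(t):=\{c_u(t):u\in B\}\quad\mbox{and}\quad\Phi(B):=\sum_{t\in V(G)}(|L_B(t)|-2)^+.$$
We have $|L_A(t)|\le2$ for $t\in A$ and $|L_A(t)|\le \ell(t)$ for $t\notin A$, so $\Phi(A)\le\sum_t(\ell(t)-2)^+$.
It therefore suffices to show that $\Phi(B')<\Phi(B)$ whenever $|B|\ge3$, $u\in B$ and $B'=B\setminus\{u\}$.

Suppose that $\Phi(B')=\Phi(B)$, and let $D:=\{t:c_u(t)\notin L_{B'}(t)\}$.
Then $u\in D$ and $v\notin D$.
Moreover $D\cap B'=\emptyset$, because for $u'\in B'$ we have $c_u(u')=c_{u''}(u')$ for any third vertex $u''\in B$.
Each $t\in D$ satisfies $|L_B(t)|=|L_{B'}(t)|+1$.
Since $\Phi(B')=\Phi(B)$, the set $L_{B'}(t)$ must consist of a single color $\tau(t)$.

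Modify $c_u$ by giving each $t\in D$ the color $\tau(t)$.
An edge with no end in $D$ is not $uv$, so it stays properly colored.
Consider an edge $tt'$ with $t\in D$.
Whether or not $t'\in D$, the new color of $t'$ equals $c_{u'}(t')$ for some $u'\in B'$, and the new color of $t$ is $\tau(t)=c_{u'}(t)$.
As $u',v\notin D$, we have $tt'\ne u'v$, so these two colors differ.
Thus $G$ is $q$-colorable, a contradiction.
\end{proof}

A clique on $q-2=k-3$ vertices leaves one more color free, and we need a different argument.
Linear algebra was used for counting cliques in critical graphs in \cite{S,AZ}.
The matrices below resemble the stresses of bipartite rigidity \cite{KNN}.

\begin{lem}\label{key2}
Let $G$ be $k$-critical, let $K$ be a clique on $q-2$ vertices, and let $x_1,x_2\in K$ be distinct.
For $i=1,2$, let $A_i\subseteq V(G)\setminus K$ be an independent set of vertices whose only non-neighbor in $K$ is $x_i$, and put $y_i:=(2|A_i|-|\nN(x_i)|)^+$.
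Then at least $y_1y_2$ pairs in $A_1\times A_2$ are non-adjacent.
\end{lem}

\begin{proof}
Let $Z_i\subseteq\mathbb R^{A_i}$ be the space of vectors whose entries sum to zero over $N(t)\cap A_i$ for every $t\in\nN(x_i)\setminus A_i$.
Then $\dim Z_i\ge y_i$.
Suppose that fewer than $y_1y_2$ pairs are non-adjacent.
Then some nonzero $A_1\times A_2$ matrix $\theta\in Z_1\otimes Z_2$ vanishes on all non-adjacent pairs.
Its columns lie in $Z_1$ and its rows lie in $Z_2$.
Choose $u\in A_1$ and $v\in A_2$ with $\theta_{uv}\ne0$, and take a $q$-coloring $c$ of $G-uv$.

Exactly two colors are absent from $K$.
One of them is $\alpha:=c(u)=c(v)$; call the other $\beta$.
Every vertex of $A_i$ has color $c(x_i)$, $\alpha$ or $\beta$.
Let $t_1$ be a neighbor of $u$ of color $c(x_1)$, and let $t_2$ be a neighbor of $v$ of color $c(x_2)$.
Then $t_i\in\nN(x_i)$, and $t_i\notin A_i$ because $A_i$ is independent.
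The sets $B_i:=N(t_i)\cap A_i$ use only the colors $\alpha$ and $\beta$, and $(u,v)\in B_1\times B_2$.
Let $\xi$ be $1$ on vertices of color $\alpha$ and $-1$ on vertices of color $\beta$.
All row sums and column sums of $\theta$ on $B_1\times B_2$ vanish, while $\xi(a)+\xi(b)=0$ for every edge $ab\neq uv$ between $B_1$ and $B_2$. Hence
$$0=\sum_{a\in B_1,\,b\in B_2}\theta_{ab}\big(\xi(a)+\xi(b)\big)=2\theta_{uv},$$
a contradiction.
\end{proof}

\section{The lower bound}
This section proves the lower bounds in both theorems.

\begin{thm}\label{Thm-lower}
For every $k\ge6$ we have $f_k(n)\ge e(T_{k-4}(n))-O(n^{3/2})$.
\end{thm}

We control a large independent set through the rows and columns of a grid, as Pegden \cite{P} does in his Zykov-type construction.
It is convenient to give each vertex a list of allowed colors from $[q]$; if no list is specified, all colors are allowed.
The next lemma is a standard type of coloring gadget.

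\begin{lem}\label{gadget}
Let $x_1,\dots,x_p$ be vertices of a graph and let $S_1,\dots,S_p\subseteq[q]$, where $q\ge 4$.
We can add $O(p)$ new vertices with lists, and edges incident with them, so that a coloring $c$ of the old vertices extends to the new ones if and only if $c(x_j)\notin S_j$ for some $j$.
\end{lem}

\begin{proof}
First let $p=3$ and $S_j=\{\gamma_j\}$.
For $j=1,2,3$ add a vertex $x'_j$ with list $\{j,4\}$.
If $\gamma_j=4$, join $x_j'$ to $x_j$.
Otherwise join both $x'_j$ and $x_j$ to a new vertex with list $\{\gamma_j,4\}$.
If $c(x_j)=\gamma_j$, then $x'_j$ can and must take color $j$; if not, it can take color $4$.
It remains to add a vertex with list $\{1,2,3\}$ adjacent to $x_1',x_2',x_3'$.

In general, add vertices $z_0,\dots,z_p$, where $z_0$ has list $\{1\}$, $z_p$ has list $\{2\}$, and the others have list $\{1,2\}$.
For each $j\in[p]$ and $\gamma\in S_j$, use the first case to forbid the colors $(1,\gamma,2)$ on $(z_{j-1},x_j,z_j)$.
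The colors of $z_0,\dots,z_p$ must change from $1$ to $2$ at some step $j$, and they may do so exactly when $c(x_j)\notin S_j$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Thm-lower}]
Call the $q=r+3$ colors $1,\dots,r,\alpha,\beta,\gamma$.
Take a complete $r$-partite graph $T$ whose parts $V_1,\dots,V_r$ are $a\times a$ grids, and give the vertices of $V_i$ the list $\{i,\alpha,\beta,\gamma\}$.
For each row of $V_i$ add a \emph{row vertex} adjacent to that row, and for each column add a \emph{column vertex} adjacent to that column.
Also add a vertex $g_i$ adjacent to all of $V_i$.
By $O(1)$ applications of Lemma~\ref{gadget}, using $O(a)$ further vertices, we impose the following conditions.
\begin{itemize}
\item Each of $\beta$ and $\gamma$ appears on some $g_i$.
\item If $g_i$ has one of the colors $\beta,\gamma$, then some column vertex of $V_i$ has the other one, and some row vertex of $V_i$ has color $i$.
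\end{itemize}
Finally, enforce the lists by adding a copy of $K_q$ whose vertices represent the colors, and joining every other vertex to the colors outside its list.
The resulting graph $H$ has $ra^2+O(a)$ vertices.

Suppose that $H$ has a $q$-coloring.
If $g_i$ has color $\beta$ or $\gamma$, then some vertex of $V_i$ has neighbors of colors $i$, $\beta$ and $\gamma$, and so it has color $\alpha$.
This happens in two different parts of $T$, which is impossible.
Hence $H$ contains a $k$-critical subgraph $G_0$.

Now let $uv\in E(T)$ with $u\in V_i$ and $v\in V_j$. We color $H-uv$.
Give $u$ color $\alpha$, the rest of its row color $\beta$, and the rest of $V_i$ color $i$.
Give the row vertex of $u$ color $i$, its column vertex color $\beta$, and $g_i$ color $\gamma$.
Do the same for $v$ and $V_j$, with $j$ in place of $i$ and with $\beta$ and $\gamma$ interchanged.
Color every other part $V_l$ with $l$.
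For each $l\in[r]$, give the uncolored vertices among $g_l$ and the row and column vertices of $V_l$ any color from $[r]\setminus\{l\}$.
This coloring is proper apart from $uv$ and meets both conditions, so it extends to $H-uv$.
Therefore $G_0$ contains every edge of $T$.

Choose $a=\sqrt{n/r}-O(1)$ so that $H$ has at most $n-k-1$ vertices.
Then $e(G_0)\ge\binom r2a^4=e(T_r(n))-O(n^{3/2})$.
To reach exactly $n$ vertices we use two classical facts (see \cite{H,JT}).
There are $k$-critical graphs of every order at least $k+2$, and the Haj\'os join of $k$-critical graphs $G_0,G_1$ is a $k$-critical graph with $|V(G_0)|+|V(G_1)|-1$ vertices and $e(G_0)+e(G_1)-1$ edges.
Taking $G_1$ of order $n-|V(G_0)|+1$ finishes the proof.
\end{proof}

\section{Stability for dense $k$-critical graphs}
Let $k\ge6$ and put
$$m:=\max\{r,\tfrac35q\},\qquad\kappa:=\min\{m,\tfrac{24}5\}.$$
Thus $m=\kappa=3,\frac{18}5,\frac{21}5$ for $k=6,7,8$, while $m=r$ and $\kappa=\frac{24}{5}$ for $k\ge9$.
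In this section $G$ runs through a sequence of $k$-critical graphs on $n\to\infty$ vertices with
\begin{equation}\label{dense}
e(G)\ge\Big(1-\frac1m\Big)\frac{n^2}2-o(n^2).
\end{equation}
We write $V:=V(G)$ and pass to subsequences freely.
All $o(\cdot)$ terms are uniform over the vertices concerned.

\begin{prop}\label{stability}
If such a sequence exists, then $k\ge9$, and there is a set $S_0$ of $n-o(n)$ vertices which contains no $K_{r+1}$ and satisfies $|\nN(x)|\le n/r+o(n)$ for all $x\in S_0$.
\end{prop}

\subsection{Removing vertices of small degree}
Following \cite{LMY}, let $V_0$ be the set of vertices lying in more than $\sqrt n$ copies of $K_q$.
The theorem of Abbott and Zhou gives $|V_0|\le q\sqrt n$.
For $U\subseteq V$ define
$$F(U):=\sum_{x\in U}\Big(|\nN(x)\cap U|+\tfrac34|\nN(x)\setminus U|\Big)-\frac{|U|^2}{m}.$$
By \eqref{dense} we have $F(V)\le o(n^2)$.
Removing a vertex $x$ from $U$ decreases $F$ by
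\begin{equation}\label{step}
\tfrac54|\nN(x)\cap U|+\tfrac34|\nN(x)\setminus U|-\frac{2|U|}m+O(1).
\end{equation}
Hence $F(V\setminus V_0)\le\varepsilon^2n^2$ for some $\varepsilon=o(1)$ with $\varepsilon\ge n^{-1/4}$.
Starting from $V\setminus V_0$, remove one vertex at a time, as long as there is one whose removal decreases $F$ by at least $\varepsilon n$.
From now on $U$ denotes the final set. If the process takes $p$ steps, then
\begin{equation}\label{FU}
-|U|^2/m\le F(U)\le\varepsilon n(\varepsilon n-p).
\end{equation}
We have $|U|\ge\sqrt\varepsilon\, n$: this is clear if $p<n/2$, and follows from \eqref{FU} otherwise.
So both $\varepsilon n$ and $\sqrt n$ are $o(|U|)$.

Give every vertex of $G$ the \emph{mass} $m/|U|$.
We write $\|S\|$ for the mass of a set $S$, so that $\|U\|=m$, and $\int_S$ for the corresponding weighted sum.
A set is \emph{negligible} if its mass is $o(1)$.
For $x\in U$ let
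$$\rho(x):=\|\nN(x)\cap U\|,\qquad \mu(x):=\|\nN(x)\setminus U\|,\qquad \phi(x):=\rho(x)+\tfrac34\mu(x).$$
From \eqref{FU}, \eqref{step} and $U\cap V_0=\emptyset$, respectively, we obtain the following.
\begin{itemize}
\item[(U1)] $\int_U\phi=m+m^2F(U)/|U|^2\le m+o(1)$.
\item[(U2)] Every $x\in U$ satisfies $\rho(x)+\frac35\mu(x)\le\frac85+o(1)$, and hence $\phi(x)\le2+o(1)$.
\item[(U3)] Every clique on $q-1$ vertices in $U$ has a negligible common neighborhood.
\end{itemize}
In this notation Lemma~\ref{key1} takes the following form.

\begin{lem}\label{lem-sum}
Let $X$, $v$, $\ell$ and $A$ be as in Lemma~\ref{key1}, with $X\subseteq U$.
Suppose that $\{t\in U\setminus A:\ell(t)=1\}$ is negligible. Then for every $z\in X$,
$$\sum_{x\in X\setminus\{z\}}\phi(x)+\min\{\phi(z),\tfrac85\}\ge m+\kappa-o(1).$$
\end{lem}

\begin{proof}
By (U3), the set where $\ell=0$ is negligible. Thus
\begin{equation}\label{once}
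\sum_{x\in X}\rho(x)=\int_U\ell\ge m-o(1),
\end{equation}
and $\ell=2+(\ell-2)^+-\mathbf 1_A$ on $U$ outside a negligible set.
Lemma~\ref{key1} now gives
$$\sum_{x\in X}\rho(x)+\int_{V\setminus U}(\ell-2)^+\ge2m-o(1).$$
Give $z$ the weight $\frac35$ and each other vertex of $X$ the weight $\omega:=1-\frac{8}{5(q-1)}$.
These $q$ weights lie in $[0,1]$ and sum to $q-2$, so any $j$ of them sum to at least $(j-2)^+$. Therefore
\begin{equation}\label{twice}
\sum_{x\in X}\rho(x)+\tfrac35\mu(z)+\omega\sum_{x\in X\setminus\{z\}}\mu(x)\ge2m-o(1).
\end{equation}
Note that $\rho(z)+\frac35\mu(z)\le\min\{\phi(z),\frac85\}+o(1)$ by (U2).
If $q\le7$, then $\omega<\frac34$ and the lemma follows from \eqref{twice}.
If $q\ge8$, then $\omega>\frac34$, and we add $\frac3{4\omega}$ times \eqref{twice} to $1-\frac3{4\omega}$ times \eqref{once}. This suffices because
$$\frac{3m}{4\omega}=\frac{15(q-1)(q-3)}{4(5q-13)}\ge\frac{525}{108}>\frac{24}5.\eqno\qedhere$$
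\end{proof}

\subsection{An elementary inequality}
Put $\psi(b):=\max\{\frac12,\frac32-b\}$.
The next lemma will bound the contribution of a single vertex of a clique.

\begin{lem}\label{lem-num}
Let $w,J,\mu\ge0$ be real numbers with $w+J\le\frac85$.
Let $b=w+J+\frac34\mu$, $y=(w-J-\mu)^+$ and $Y\ge y$. Then, with the convention $0/0=0$,
$$h:=2w+\psi(b)J-\max\{wb,\ w^2+y(Y-y)\}\le\frac45+\frac{y}{5Y}.$$
Equality is possible only if $y=Y>0$ or $b\ge\frac85$.
\end{lem}

\begin{proof}
\emph{Case 1: $\mu=0$ and $J\le w$.}
Here we do not use $w+J\le\frac85$, and we show that equality forces $y=Y>0$.
We have $h=g-(yY-E)^+$, where
$$g:=w(2-b)+\psi(b)J\quad\mbox{and}\quad E:=y^2+wJ=wy+J^2.$$
If $w^2\le\frac15$, then $b<1$ and $g=b(\frac32-b)+\frac w2\le\frac9{16}+\frac w2<\frac45$.
So assume $w^2>\frac15$, and let $x:=J/w\in[0,1]$.
Then $g$ is the larger of
$$w(2+\tfrac x2)-w^2(1+x)\le\frac{(4+x)^2}{16(1+x)}\quad\mbox{and}\quad w(2+\tfrac{3x}2)-w^2(1+x)^2\le\frac{(4+3x)^2}{16(1+x)^2}.$$
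Since $(4+3x)^2\le(4+x)^2(1+x)$, we get
$$g\le\frac{(4+x)^2}{16(1+x)}=1-\frac{x(8-x)}{16(1+x)}\le1-\frac{x}{5(1-x+x^2)}=\frac45+\frac{y^2}{5E}.$$
The second inequality holds, and is strict for $x>0$, because
$$5(8-x)(1-x+x^2)-16(1+x)=24-61x+45x^2-5x^3\ge24-61x+40x^2>0.$$
If $yY>E$, then $E\ge wy$ gives
$$\frac{y^2}{5E}-\frac y{5Y}\le\frac{y^2}{5E^2}(yY-E)\le\frac{yY-E}{5w^2}<yY-E,$$
so the desired inequality is strict.
If $yY\le E$, it follows from $y^2/E\le y/Y$.
Equality then requires $x=0$, in which case $E=y^2>0$ and so $Y=y>0$.

\emph{Case 2: $J+\mu\le w$.}
Replace $(J,\mu)$ by $(J+\mu,0)$.
This preserves $y$, increases $b$ by $\mu/4$, and decreases $\psi(b)$ by at most $\mu/4$.
So $h$ increases by at least $\frac\mu2-\frac\mu4(J+w)\ge0$, and Case 1 applies.

\emph{Case 3: $J+\mu>w$.}
Now $y=0$ and $h=w(2-b)+\psi(b)J$, which does not decrease when $\mu$ decreases.
If $J\le w$, lower $\mu$ to $w-J$; then Case 2 gives $h<\frac45$.
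If $J>w$, lower $\mu$ to $0$.
With $b':=w+J\le\frac85$ fixed, $h$ is then an affine function of $w\in[0,b'/2]$.
At $w=b'/2$ it is less than $\frac45$ by Case 1.
At $w=0$ it equals $b'\psi(b')\le\max\{\frac9{16},\frac{b'}2\}\le\frac45$, with equality only if $b'=\frac85$.
\end{proof}

\subsection{The proofs of Proposition \ref{stability} and Theorem \ref{Thm-small}}
Let $K=\{x_1,\dots,x_s\}\subseteq U$ be a clique, ordered so that the numbers $b_j:=\phi(x_j)$ are non-decreasing.
Let $V_j$ be the set of vertices of $U$ whose first non-neighbor in $K$ is $x_j$. Clearly $\|V_j\|\le b_j$.
We call $K$ (more precisely, a sequence of such cliques) \emph{admissible} if every $t\in U$ outside a negligible set lies in some $V_j$ and satisfies $\phi(t)\ge b_j-o(1)$.

\begin{lem}\label{lem-clique}
There is no admissible clique with $s\in\{r+1,r+2\}$.
\end{lem}

\begin{proof}
Suppose that $K$ is one.
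By (U2), the finitely many parameters defined below are bounded.
Passing to a subsequence, we replace them by their limits and omit $o(1)$ terms from inequalities between them.
Let $W_j$ be the set of vertices of $U\setminus K$ whose only non-neighbor in $K$ is $x_j$. Put
$$\delta:=m-\sum_{j=1}^rb_j,\qquad\zeta:=2-b_{r+1}\ge0,\qquad\sigma:=\delta+\zeta.$$
By (U1) and admissibility,
$$m\ge\int_U\phi\ge mb_{r+1}-\sum_{j=1}^rb_j(b_{r+1}-b_j)=\delta b_{r+1}+\sum_{j=1}^rb_j^2.$$
Rearranging, we obtain
\begin{equation}\label{greedy}
m-r+\sum_{j=1}^r(1-b_j)^2\le\delta\zeta\le\frac{\sigma^2}4.
\end{equation}
It follows that $\delta\ge0$: this is clear if $\zeta>0$, and if $\zeta=0$ then $m=r$ and $b_1=\dots=b_r=1$.
Hence $\sigma\ge2\sqrt{m-r}$, and checking the three values of $m$ gives
\begin{equation}\label{five}
\kappa+\sigma=m+\sigma\ge5\qquad\mbox{for }k\in\{6,7,8\}.
\end{equation}

\medskip
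\noindent\emph{Case 1: $s=r+2=q-1$.}
Let $W:=\bigcup_jW_j$.
Outside a negligible set, every vertex of $U\setminus W$ has at least two non-neighbors in $K$. Since $\rho(x_s)\le\frac85$,
$$\|W\|\ge2m-\sum_{j=1}^s\rho(x_j)\ge m+\sigma-\tfrac{18}5>0.$$
Take $v\in W_j$ and $X:=K\cup\{v\}$.
A vertex whose only non-neighbor in $X$ is $v$ or $x_j$ is a common neighbor of the clique $K$ or of the clique $X\setminus\{x_j\}$.
By (U3), Lemma~\ref{lem-sum} applies, and with $z=x_s$ it gives
\begin{equation}\label{phiv}
\phi(v)\ge\kappa+\sigma-2-\min\{b_s,\tfrac85\}-o(1)\qquad\mbox{for all }v\in W.
\end{equation}
Let $\lambda:=\kappa+\sigma-\frac{18}5$.
Then $\lambda>1$ and $\phi\ge\lambda-o(1)$ on $W$, so $\lambda\le2$ by (U2).
From (U1) we get
\begin{equation}\label{balance}
\big(m+\sigma-\tfrac{18}5\big)(\lambda-1)\le\int_U(\phi-1)^+\le\int_U(1-\phi)^+\le\sum_{j=1}^sb_j(1-b_j)^+.
\end{equation}

Suppose that $k\ge9$.
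Then $\lambda=\sigma+\frac65\le 2$, so $\zeta<1$ and $b_{r+1}>1$.
By \eqref{greedy} and the Cauchy--Schwarz inequality, the right side of \eqref{balance} is at most $\frac12\sqrt r\,\sigma$.
The left side is at least $(r-\frac{18}5)(\sigma+\frac15)$.
This is a contradiction, as $r-\frac{18}5>\frac12\sqrt r$ for $r\ge5$.

Suppose that $k\le8$.
By \eqref{five} we have $\lambda\ge\frac75$, and by \eqref{five}, \eqref{phiv} and (U2) we have $b_s\ge1$.
In \eqref{balance} we use $b(1-b)^+\le\frac14$ for $j=r+1$, and $b(1-b)^+\le\frac1{12}+2(1-b)^2$ for $j\le r$.
Together with \eqref{greedy}, this yields
$$\lambda(\lambda-1)-\frac14-\frac r{12}-\frac{\sigma^2}2+2(m-r)\le0,\qquad\mbox{where }\sigma=\lambda+\tfrac{18}5-m.$$
For $k=6,7,8$ the left side equals, respectively,
$$\tfrac12(\lambda-\tfrac85)^2+\tfrac{37}{300},\qquad\tfrac12(\lambda-1)^2+\tfrac15,\qquad\tfrac12(\lambda-\tfrac25)^2-\tfrac{133}{300}.$$
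All three are positive for $\lambda\ge\frac75$, a contradiction.

\medskip
\noindent\emph{Case 2: $s=r+1=q-2$.}
Let $u,u'\in W_j$ be adjacent, and take $X:=K\cup\{u,u'\}$ and $v:=x_j$.
A vertex whose only non-neighbor in $X$ is $u$, $u'$ or $x_j$ is a common neighbor of $K$ or of the clique $X\setminus\{x_j\}$.
By admissibility and (U3), Lemma~\ref{lem-sum} applies, and with $z=x_s$ it gives
$$\phi(u)+\phi(u')\ge\kappa+\delta-\min\{2-\zeta,\tfrac85\}-o(1)\ge3-o(1).$$
The last step uses $\kappa=\frac{24}5$ if $k\ge9$, and \eqref{five} otherwise.
So for a suitable $\eta=o(1)$, each set
$$A_j:=\{u\in W_j:\phi(u)<\tfrac32-\eta\}$$
is independent. Put
$$w_j:=\|A_j\|,\qquad J_j:=\rho(x_j)-w_j,\qquad y_j:=(w_j-J_j-\mu(x_j))^+,\qquad Y:=\sum_{j=1}^sy_j.$$
Note that $y_j=(2\|A_j\|-\|\nN(x_j)\|)^+$.
Applying Lemma~\ref{key2} to $A_j$ and each other $A_i$, we find that $\int_{A_j}\rho\ge w_j^2+y_j(Y-y_j)$.
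As $A_j\subseteq V_j$, it follows that
\begin{equation}\label{inside}
\int_{A_j}\phi\ge\max\{w_jb_j,\ w_j^2+y_j(Y-y_j)\}.
\end{equation}
Next, every $t\in U\setminus\bigcup_jA_j$ outside a negligible set satisfies
\begin{equation}\label{outside}
2-\phi(t)\le\sum_{j:\,t\in\nN(x_j)}\psi(b_j)+o(1).
\end{equation}
Indeed, if $t\in W_j\setminus A_j$, then $2-\phi(t)\le\frac12+o(1)$.
Otherwise $t$ lies in some $V_j$ and has a second non-neighbor $x_i$, and we use $2-b_j\le\psi(b_j)+\psi(b_i)$.

Combining (U1), \eqref{inside}, \eqref{outside} and Lemma~\ref{lem-num}, we obtain
\begin{align*}
m\le\int_U(2-\phi)&\le\sum_{j=1}^{r+1}\Big(2w_j+\psi(b_j)J_j-\max\{w_jb_j,\ w_j^2+y_j(Y-y_j)\}\Big)\\
&\le\tfrac45(r+1)+\tfrac15=\tfrac45r+1.
\end{align*}
This is false unless $k\in\{8,9\}$, and then equality holds throughout.
At most one index has $y_j=Y>0$, so Lemma~\ref{lem-num} gives $b_j\ge\frac85$ for all other $j$.
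Since $r\ge 4$, we get $\sum_{j\le r}b_j\ge\frac85(r-1)>\frac45r+1=m$.
This contradicts $\delta\ge0$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{stability}]
Choose $x_1,x_2,\ldots\in U$ in turn, so that $x_j$ minimizes $\phi$ among the common neighbors of $x_1,\dots,x_{j-1}$ in $U$.
Stop when there is no such vertex or when $r+2$ vertices have been chosen.
By (U3) the resulting clique is admissible, so it has $s\le r$ vertices by Lemma~\ref{lem-clique}.
Then $V_1,\dots,V_s$ partition $U$, and $\phi\ge b_j\ge\|V_j\|$ on $V_j$. Hence, with no error term,
\begin{equation}\label{CS}
\int_U\phi\ge\sum_{j=1}^s\|V_j\|^2\ge\frac{m^2}{s}\ge\frac{m^2}r.
\end{equation}
By (U1) this forces $m=r$, that is, $k\ge9$.
It also gives $F(U)\ge0$, so $p\le\varepsilon n$ by \eqref{FU}, and $|U|=n-o(n)$.

The inequalities in \eqref{CS} are tight up to $o(1)$, so $s=r$ and $\|V_j\|=1+o(1)$ for all $j$.
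Thus $\phi\ge1-o(1)$ on $U$.
By (U1), there is a set $S_0\subseteq U$ of $n-o(n)$ vertices on which $\phi=1+o(1)$.
Each $x\in S_0$ has $|\nN(x)|\le n/r+o(n)$.

Suppose that $S_0$ contains a $K_{r+1}$, and extend it by one more vertex of $S_0$ if possible.
The common neighborhood of the resulting clique is negligible, either because it avoids $S_0$ or by (U3).
So this clique is admissible, contrary to Lemma~\ref{lem-clique}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Thm-small}]
The lower bounds are given by Theorem~\ref{Thm-lower}.
For $k=6,7,8$ we have $\frac12(1-\frac1m)=\frac13,\frac{13}{36},\frac8{21}$, and by Proposition~\ref{stability} no sequence of $k$-critical graphs satisfies \eqref{dense}.
\end{proof}

\section{The second-order term}
We use the theorem of Andr\'asfai, Erd\H{o}s and S\'os \cite{AES}: a $K_{r+1}$-free graph on $n$ vertices with minimum degree greater than $\frac{3r-4}{3r-1}n$ is $r$-colorable.

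\begin{proof}[\bf Proof of Theorem \ref{Thm-general}]
By Theorem~\ref{Thm-lower}, only the upper bound remains.
If it fails, there is a sequence of $k$-critical graphs $G$ with $e(G)\ge e(T_r(n))-o(n^{3/2})$, where $r\ge5$.
Put $a:=n/r$.
By \cite{AES}, the set $S_0$ of Proposition~\ref{stability} splits into independent sets $P_1,\dots,P_r$.
Each has size at most $a+o(n)$, and hence size $a+o(n)$.
So every vertex of $P_j$ has $o(n)$ non-neighbors outside $P_j$. We claim that
\begin{itemize}
\item[$(*)$] no clique $Q$ on $r-1$ vertices has at least $\frac35a$ common neighbors in each of two parts $P_i,P_j$.
\end{itemize}
Otherwise, choose adjacent common neighbors $x_1\in P_i$ and $x_2\in P_j$ of $Q$.
Apply Lemma~\ref{key2} to $K=Q\cup\{x_1,x_2\}$, with $A_1\subseteq P_i$ and $A_2\subseteq P_j$ as large as possible.
Then $y_1,y_2\ge\frac15a-o(n)$, so there are $\Omega(n^2)$ non-adjacent pairs between $P_i$ and $P_j$, which is impossible.

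\medskip
\noindent\emph{Extending the partition.}
Let $S:=\{x:|\nN(x)|\le\frac54a\}\supseteq S_0$.
Suppose that $z\in S$ has a neighbor in every $P_j$.
Order the parts by decreasing number of non-neighbors of $z$, so that the $i$th part contains at most $\frac5{4i}a$ of them.
Greedily choose pairwise adjacent neighbors of $z$ in the first $r-2$ parts, in this order.
Together with $z$ they form a clique with at least $\frac{11}{16}a-o(n)$ common neighbors in each of the last two parts, contrary to $(*)$.

Thus $S$ is partitioned into the sets $S_j:=\{z\in S:N(z)\cap P_j=\emptyset\}\supseteq P_j$.
Each $z\in S_j$ has at most $\frac14a+o(n)$ non-neighbors outside $P_j$.
Suppose that $z,z'\in S_j$ are adjacent.
All but at most $\frac12a+o(n)$ vertices of the other $r-1\ge4$ parts are common neighbors of $z$ and $z'$, so two of these parts contain at least $\frac56a-o(n)$ common neighbors each.
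Extending $zz'$ greedily by one vertex from each of the remaining $r-3$ parts again contradicts $(*)$.
Hence every $S_j$ is independent.

Call a non-adjacent pair \emph{missing} if its vertices lie in different sets $S_j$, and let $M$ be the number of missing pairs.
Let $Z:=V(G)\setminus S$, so $|Z|=o(n)$. Counting ordered non-adjacent pairs gives
$$n^2-2e(G)\ge\frac{(n-|Z|)^2}{r}+2M+2|Z|\big(\tfrac54a-|Z|\big)\ge\frac{n^2}r+2M+\tfrac13a|Z|.$$
Therefore
\begin{equation}\label{few}
M=o(n^{3/2})\quad\mbox{and}\quad|Z|=o(\sqrt n).
\end{equation}

\medskip
\noindent\emph{Finding rows and columns.}
Call a vertex of $S$ \emph{good} if it lies in at most $\sqrt n$ missing pairs.
Let $B$ consist of $Z$ and the vertices lying in at least $a/(2q)$ missing pairs.
By \eqref{few}, all but $o(n)$ vertices are good, and $|B|=o(\sqrt n)$.
The vertices of $B$ with fewer than $4\sqrt n$ good neighbors in $S_2$ have $o(n)$ such neighbors in total.
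So we can fix a good vertex $v\in S_2$ such that every neighbor of $v$ in $B$ has at least $4\sqrt n$ good neighbors in $S_2$.
Let $A$ be the set of good neighbors of $v$ in $S_1$. Then $|A|\ge a/2$.

Take $u\in A$ and a $q$-coloring of $G-uv$.
Choose a most frequent color on each $S_j$; it occurs there at least $a/(2q)$ times.
These $r$ colors are distinct by \eqref{few}, and we call them $1,\dots,r$.
A good vertex of $S_i$ cannot have a color in $[r]\setminus\{i\}$.
In particular, the common color $\alpha$ of $u$ and $v$ is not in $[r]$.
Exactly two colors lie outside $[r]\cup\{\alpha\}$.

Let $t(u)$ be a neighbor of $u$ of color $1$.
It lies outside $S_1$ and has at least $a/(2q)$ non-neighbors in $S_1$, so $t(u)\in B$.
In the same way, $v$ has a neighbor $t'\in B$ of color $2$.
More than $2\sqrt n$ good vertices of $S_2\setminus\{v\}$ are adjacent to both $t'$ and $u$, and their colors lie outside $[r]\cup\{\alpha\}$.
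Hence one of the two remaining colors occurs more than $\sqrt n$ times on $S_2$, and so on no good vertex of $S_1$.
Let $\gamma$ be the other remaining color.
Then every vertex of $A\setminus\{u\}$ adjacent to $t(u)$ has color $\gamma$.
Let $s(u)$ be a neighbor of $u$ of color $\gamma$. We conclude that
$$s(u)\notin S_1\quad\mbox{and}\quad N(s(u))\cap N(t(u))\cap A=\{u\}.$$

The nonempty sets $R_t:=\{u\in A:t(u)=t\}$, for $t\in B$, partition $A$.
For $u\in R_t$, the only neighbor of $s(u)$ in $R_t$ is $u$.
So the vertices $s(u)$ with $u\in R_t$ are distinct, and at least $|R_t|-|Z|$ of them lie in $S\setminus S_1$.
Each of these forms $|R_t|-1$ missing pairs with $R_t$.
By the Cauchy--Schwarz inequality,
$$M\ge\sum_{t:\,R_t\ne\emptyset}(|R_t|-|Z|)(|R_t|-1)\ge\frac{|A|^2}{|B|}-(|Z|+1)|A|.$$
Since $|A|\ge a/2$ and $|B|,|Z|=o(\sqrt n)$, this gives $M/n^{3/2}\to\infty$, which contradicts \eqref{few}.
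\end{proof}

We expect that Theorem~\ref{Thm-general} also holds for $k=7$ and $k=8$.
Our proof does not reach these values; for instance, the bound $\frac45r+1$ in the proof of Lemma~\ref{lem-clique} exceeds $r$ when $r<5$.
It also remains open whether $f_6(n)=(\frac14+o(1))n^2$, and we obtain no new bounds for $k=4$ and $k=5$.

\begin{thebibliography}{99}

\bibitem{AZ}
H. L. Abbott and B. Zhou,
On a conjecture of Gallai concerning complete subgraphs of $k$-critical graphs,
\emph{Discrete Math.} \textbf{100} (1992), 223--228.

\bibitem{AES}
B. Andr\'asfai, P. Erd\H{o}s and V. T. S\'os,
On the connection between chromatic number, maximal clique and minimal degree of a graph,
\emph{Discrete Math.} \textbf{8} (1974), 205--218.

\bibitem{BN}
B. Bollob\'as and V. Nikiforov,
The sum of degrees in cliques,
\emph{Electron. J. Combin.} \textbf{12} (2005), N21.

\bibitem{D}
G. A. Dirac,
A property of 4-chromatic graphs and some remarks on critical graphs,
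\emph{J. London Math. Soc.} \textbf{27} (1952), 85--92.

\bibitem{GM}
J. Gao and J. Ma,
Tight bounds towards a conjecture of Gallai,
\emph{Combinatorica} \textbf{43} (2023); arXiv:2205.14556.

\bibitem{H}
G. Haj\'os,
\"Uber eine Konstruktion nicht $n$-f\"arbbarer Graphen,
\emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe} \textbf{10} (1961), 116--117.

\bibitem{JT}
T. R. Jensen and B. Toft,
\emph{Graph Coloring Problems},
Wiley, New York, 1995.

\bibitem{KNN}
G. Kalai, E. Nevo and I. Novik,
Bipartite rigidity,
\emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 5515--5545.

\bibitem{LMY}
C. Luo, J. Ma and T. Yang,
On the maximum number of edges in $k$-critical graphs,
\emph{Combin. Probab. Comput.} \textbf{32} (2023); arXiv:2301.01656.

\bibitem{P}
W. Pegden,
Critical graphs without triangles: an optimum density construction,
\emph{Combinatorica} \textbf{33} (2013), 495--512.

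\bibitem{S}
M. Stiebitz,
Subgraphs of colour-critical graphs,
\emph{Combinatorica} \textbf{7} (1987), 303--312.

\bibitem{Toft70}
B. Toft,
On the maximal number of edges of critical $k$-chromatic graphs,
\emph{Studia Sci. Math. Hungar.} \textbf{5} (1970), 461--470.

\bibitem{W}
H. Wang,
Equality in the clique bound for critical graphs,
arXiv:2611.26330, 2026.

\end{thebibliography}

\end{document}
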